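\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cA{{\cal A}}\def\cC{{\cal C}}\def\cE{{\cal E}}\def\cG{{\cal G}}
\def\cH{{\cal H}}\def\cJ{{\cal J}}\def\cN{{\cal N}}\def\cS{{\cal S}}
\def\cU{{\cal U}}\def\cV{{\cal V}}\def\cW{{\cal W}}\def\cX{{\cal X}}
\def\sK{{\sf K}}\def\op{{\sf p}}
\def\ve{\varepsilon}\def\wt{\widetilde}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\area}{area}

\begin{document}

\begin{center}
{\bf A WULFF CONSTRUCTION FOR THE RANGE\\ OF SIMPLE RANDOM WALK}
\end{center}
\begin{center}
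Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study how the first $t$ steps of simple random walk cut up $\Z^d$, $d\ge3$, at scale $N$, in the whole range $N^{d-1}\ll t\ll N^d$. The partition into vacant components satisfies a large deviation principle at speed $N^{2d-2}/t$. The rate function is $u_*^2/(2d)$ times the square of the Euclidean area of the interfaces, where $u_*$ is the critical level of random interlacements. We deduce that a walk conditioned to enclose a large volume encloses a round ball, and that the cost of quickly disconnecting a body from infinity is governed by an enclosing surface of least area. We also determine this cost when $t$ is of order $N^d$, where area gives way to capacity.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The trace of simple random walk on $\Z^d$, $d\ge3$, is thin and rarely separates large sets. Li and Sznitman \cite{LS15} proved a large deviation principle at speed $N^{d-2}$ for the occupation-time profile of random interlacements. They asked whether the disconnection of a macroscopic body comes from a profile that reaches, all around the body, the critical level $u_*$ for percolation of the vacant set. The answer is now known to be positive, both for interlacements and for the walk. It follows from the lower bounds of \cite{LS14,Li}, the upper bounds of \cite{S17,NS}, and the sharpness of the phase transition \cite{DGRST}. For a regular compact set $K$ and $K_N=(NK)\cap\Z^d$,
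\begin{equation}\label{0.1}
\lim_N\frac1{N^{d-2}}\log P_0[\text{the walk disconnects $K_N$ from infinity}]=-\frac{u_*}{d}\cp_{\R^d}(K),
\end{equation}
where $\cp_{\R^d}$ is the Brownian capacity. This is very different from Bernoulli percolation and the Ising and Potts models. There the cost is carried by interfaces, and the Wulff construction describes the resulting shapes \cite{Cerf,Bod,CP}.

The strategy behind (\ref{0.1}) takes a time at least of order $N^d$, whereas a surface around $K_N$ has only about $N^{d-1}$ sites. This article treats the times in between. We find that there the walk has a Wulff theory of its own, which is isotropic and has an explicit constant.

\medskip
Let us state the results. We write $\cV_t=\Z^d\setminus\{X_0,\dots,X_t\}$ for the vacant set of the discrete time walk started at the origin. The {\it hull} $\cH_t$ is the complement of the infinite component of $\cV_t$. We set
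\begin{equation}\label{0.2}
\kappa=\frac{u_*^2}{2d},
\end{equation}
with interlacements normalized, as in \cite{S10,LS15}, to have mean occupation time $u$ at level $u$. Unless stated otherwise, limits are taken along an arbitrary sequence of pairs $(N,t)$, with $N$ real, such that
\begin{equation}\label{0.3}
t/N^{d-1}\to\infty\ \text{ and }\ t/N^d\to0,\qquad\text{and we set }\ s_N=N^{2d-2}/t .
\end{equation}
With $[\,\cdot\,]$ the integer part, we record the macroscopic partition produced by the walk through the function
\begin{equation}\label{0.4}
\Pi_N(z,z')=1\{\text{$[Nz]$ and $[Nz']$ lie in the same component of $\cV_t$}\}.
\end{equation}
It belongs to the space $\cX$ of measurable $\{0,1\}$-valued functions on $\R^d\times\R^d$, with the $L^1_{\rm loc}$-topology. If $\Pi=\sum_i1_{E_i\times E_i}$ for a countable measurable partition $(E_i)$ of $\R^d$, the area of its interfaces is
\begin{equation}\label{0.5}
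\cA(\Pi)=\frac12\sum_i\Per(E_i),
\end{equation}
where $\Per$ is the Euclidean perimeter. For all other $\Pi$ we set $\cA(\Pi)=\infty$. Our main result, Theorem \ref{thm:ldp}, is that under (\ref{0.3})
\begin{equation}\label{0.6}
\begin{array}{l}
\text{$\Pi_N$ satisfies a large deviation principle on $\cX$ at speed $s_N$,}\\
\text{with good rate function $\kappa\cA^2$.}
\end{array}
\end{equation}
The ratios in (\ref{0.3}) may converge arbitrarily slowly, and there is no bound on the number of cells.

We give three applications. For a convex or smooth body $K$, let $a(K)$ be the infimum of $\Per(E)$ over sets $E\supseteq K$ of finite volume. Theorem \ref{thm:body} shows that under (\ref{0.3})
\begin{equation}\label{0.7}
\log P_0[K_N\subseteq\cH_t]\sim-\kappa\,a(K)^2\,\frac{N^{2d-2}}{t}.
\end{equation}
Next, let $\omega$ be the perimeter of the Euclidean ball of volume one. Theorem \ref{thm:hull} shows that for $t\ll V\ll t^{d/(d-1)}$
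\begin{equation}\label{0.8}
\log P_0[\,|\cH_t|\ge V]\sim-\kappa\,\omega^2\,\frac{V^{2-2/d}}{t},
\end{equation}
and that, given this event, the hull is asymptotically a Euclidean ball filled by a single vacant component. Up to a constant, $t^{d/(d-1)}$ is the largest volume that a path of $t$ steps can enclose. Finally, Theorem \ref{thm:cross} shows that when $t/N^d\to\tau\in(0,\infty)$,
\begin{equation}\label{0.9}
\lim_N\frac1{N^{d-2}}\log P_0[K_N\subseteq\cH_t]=-J(\tau).
\end{equation}
Here $J$ is given by the variational problem (\ref{6.J}), which is of Allen--Cahn type. As $\tau\to\infty$, $J(\tau)$ decreases to the rate in (\ref{0.1}).

\medskip
The constant $\kappa$ can be guessed from the rate function of \cite{LS15}. An occupation profile $\varphi^2$ takes time $\int\varphi^2$ and costs $\frac1{2d}\int|\nabla\varphi|^2$. It closes a surface of area $A$ if it equals $u_*$ there. The best profile is $u_*e^{-2r/w}$, where $r$ is the distance to the surface. It takes time $t=u_*wA$ and costs $u_*A/(2dw)=\kappa A^2/t$. Thus the walk forms a film of width $w$, and (\ref{0.3}) says that $1\ll w\ll N$.

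The closest earlier results concern discrete cylinders, where disconnection occurs when the local time of a flat cross-section becomes critical, see \cite{DS,LLW}. Round holes appear in \cite{S19}, at speed $N^{d-2}$ and as minimizers of capacity. For strongly correlated Gaussian fields, disconnection is related to minimal surfaces in \cite{CMN}.

\medskip
We turn to the proofs. The difficulty in the upper bound is that the interfaces may have any shape and location, while $w$ may be tiny compared with $N$. All entropy factors must therefore be controlled per unit of area. We adapt the good blocks of Sznitman \cite{S17}, decoupled by the soft local times of \cite{PT}, and use them on all dyadic scales up to a small power of $w$. Apart from a negligible set, interfaces then lie in blocks that the walk visits often. A greedy procedure extracts a sparse family of these blocks whose massive equilibrium potential is close to one on nearly all the others. The outcome, Theorem \ref{thm:energy}, is a function with the correct bounds on mass and energy, which equals one on the interfaces except for a set of small area. The inequality of Modica and Mortola \cite{MM} turns these bounds into a sharp bound on area. This route does not use the solidification estimates of \cite{NS}. For the lower bound the walk closes flat patches one after another. On each patch we use a tilted walk, in the spirit of \cite{LS14,Li}; see also \cite{Short}.

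Section 1 gathers notation and known results. Section 2 introduces the blocks, and Section 3 proves the energy estimate. Section 4 contains the lower bounds. We prove (\ref{0.6}) in Section 5 and (\ref{0.7})--(\ref{0.9}) in Section 6, which ends with what remains open. The letters $c,C$ denote positive constants whose values may vary. They depend on $d$ and on the parameters that are fixed in the argument at hand, but never on the scales $\ell,w,t,N$.

\section{Some facts about excursions and partitions}

In this section we fix notation, state the percolation estimates we need, and prove a compactness lemma for partitions.

We write $|A|$ for the cardinality or the Lebesgue measure of $A$, and $\area$ for the $(d-1)$-dimensional Hausdorff measure. Distances, diameters and the lattice balls $B(x,r)$ refer to the supremum norm, unless we say otherwise. We use \cite{AFP} for functions of bounded variation and \cite{LL} for random walk estimates. The entrance, return and exit times of $A$ are $H_A,\wt H_A,T_A$. For finite $A$ we set $e_A(x)=P_x[\wt H_A=\infty]1_A(x)$, $\cp(A)=\sum_xe_A(x)$ and $\bar e_A=e_A/\cp(A)$.

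Let $\op$ be the transition operator and $\cE(f)=\langle f,f-\op f\rangle=\frac1{2d}\sum_{\{x,y\}}(f(x)-f(y))^2$, where the sum runs over edges. For $\lambda>0$ set $\cE_\lambda(f)=\cE(f)+\lambda\|f\|_2^2$ and
\[
f_A^\lambda(x)=E_x[(1+\lambda)^{-H_A}],\quad e^\lambda_A=(1+\lambda-\op)f^\lambda_A,\quad \cp_\lambda(A)=\sum_xe_A^\lambda(x)=\cE_\lambda(f_A^\lambda).
\]
The measure $e^\lambda_A$ is non-negative and supported on $A$. The number $\cp_\lambda(A)\ge\cp(A)$ is the minimum of $\cE_\lambda(g)$ over functions $g\ge1$ on $A$. With $G_\lambda=(1+\lambda-\op)^{-1}$, the product $G_\lambda(x,y)e^\lambda_A(y)$ is the probability that the last visit to $A$ occurs at $y$, for the walk from $x$ killed with probability $\lambda/(1+\lambda)$ before each step.

To a large power of two $\ell$ and a base point $x\in\Z^d$ we attach the lattice boxes
\begin{equation}\label{1.boxes}
B=x+[0,\ell)^d\ \subseteq\ D=B(x,5\ell)\ \subseteq\ U=B(x,\ell^2).
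\end{equation}
We have $c\ell^{d-2}\le\cp(D)\le C\ell^{d-2}$, and $e_D\ge c/\ell$ on the inner boundary of $D$. Moreover
\begin{equation}\label{1.return}
P_y[H_D<\infty]\le C/\ell\quad\text{for }y\notin U.
\end{equation}
The {\it excursions} of a trajectory are its successive pieces from an entrance in $D$ to the next exit from $U$. Let $\cJ=(\cJ^u)_{u>0}$ be the increasing family of Poisson processes of excursions with intensities $uP_{e_D}[X_{\cdot\wedge T_U}\in\cdot\,]$. Let $\cW^u$ be the set of points of $D$ that $\cJ^u$ does not visit.

It is convenient to follow the walk $X^0=X$ by independent copies $X^1,X^2,\dots$, all started at $0$, and to order time lexicographically. Each pair $(D,U)$ then has an infinite sequence of excursions. The same holds for random interlacements, with trajectories ordered by their labels.

\begin{lemma}\label{lem:slt}
Consider finitely many pairs $(D,U)$ at scale $\ell$, with $0\notin U$ and with base points at mutual distance at least $3\ell^2$. One can couple $X^0,X^1,\dots$ with independent copies of $\cJ$, one for each pair, so that the following holds. Given $0<a<b<a'$, each pair has an event of probability at least $1-Ce^{-c\ell}$, depending only on its copy of $\cJ$, on which
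\begin{equation}\label{1.sandwich}
\cJ^a\subseteq\{\text{the first $\lceil b\cp(D)\rceil$ excursions}\}\subseteq\cJ^{a'} .
\end{equation}
The same holds for the excursions of random interlacements and one arbitrary pair.
\end{lemma}

\begin{proof}
For $y$ at distance $r\ge\ell^{3/2}/2$ from the base point $x$, the law of $X_{H_D}$ under $P_y[\,\cdot\,|H_D<\infty]$ is $(1+O(\ell/r))\bar e_D$, see \cite[Section 6.5]{LL}. Let $y$ be on the inner boundary of $U'=B(x,\ell^{3/2})$. The paths from $y$ that reach $D$ only after leaving $U$ carry a fraction $O(\ell^{-1/2})$ of the hitting probability. Therefore
\[
P_y[H_D<T_U,\ X_{H_D}=\cdot\,]=(1+O(\ell^{-1/2}))\,P_y[H_D<\infty]\,\bar e_D .
\]
A path from outside $U$ can reach $D$ only during one of its trips from $U'$ to $U^c$, and $U$ meets no box of another pair. Hence, given all earlier excursions and the pair in which the next one occurs, that excursion has a density in $[1-\delta,1+\delta]$ with respect to $P_{\bar e_D}[X_{\cdot\wedge T_U}\in\cdot\,]$, where $\delta=C\ell^{-1/2}$. This is also true for interlacements, since a new trajectory enters $D$ with law $\bar e_D$.

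We sample each excursion from the Poisson process of its pair by soft local times \cite[Section 4]{PT}. That is, we add to the current soft local time the smallest multiple of the conditional density that captures a new point. This point has the required law, and the remaining points, shifted down, form a fresh Poisson process. By the density bounds, for each $n$ there is an $s$ such that the first $n$ excursions of the pair contain $\cJ^{(1-\delta)s}$ and are contained in $\cJ^{(1+\delta)s}$. For large $\ell$ this gives (\ref{1.sandwich}) on the event $|\cJ^{(a+b)/2}|<\lceil b\cp(D)\rceil<|\cJ^{(b+a')/2}|$. Poisson tail bounds finish the proof.
\end{proof}

We use the following theorem of \cite{DGRST} on the vacant set $\cV^u$ of random interlacements. Let $0<v<u<u_*<u'$. With probability at least $1-Ce^{-R^c}$:
\begin{itemize}
\item $\cV^u\cap B(0,R)$ has a component of diameter at least $R/5$;
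\item all its components of diameter at least $R/10$ are connected in $\cV^v\cap B(0,2R)$;
\item $0$ is not connected in $\cV^{u'}$ to distance $R$.
\end{itemize}

\begin{lemma}\label{lem:local} $(0<v<u<u_*<u')$

With probability at least $1-Ce^{-\ell^c}$, in the notation of (\ref{1.boxes}):
\begin{enumerate}
\item[\rm i)] $\cW^u\cap B$ contains a connected set of diameter at least $\ell/12$;
\item[\rm ii)] any two connected subsets of $\cW^u\cap B(x,4\ell)$ of diameter at least $\ell/24$ are connected in $\cW^v$;
\item[\rm iii)] $x$ is not connected in $\cW^{u'}$ to the inner boundary of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of interlacement excursions up to level $u$ is a sum of a Poisson number, with mean $u\cp(D)$, of independent variables. By (\ref{1.return}) each of these exceeds $k\ge1$ with probability at most $(C/\ell)^k$. So for fixed $\gamma>0$ the sum lies between $(u\pm\gamma/2)\cp(D)$, except with probability $Ce^{-c\ell}$. Lemma \ref{lem:slt} now gives $\cW^{u+\gamma}\subseteq\cV^u\cap D\subseteq\cW^{u-\gamma}$, with the same error, for any finite set of levels. It thus suffices to prove the claims for the sets $\cV^u\cap D$.

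Then i) and iii) are immediate. For ii), take an even $R\in[\ell/25,\ell/24]$. Around every $y\in B(x,4\ell)$, require existence at radius $R/2$ and uniqueness at radius $R$. The components of diameter at least $R/10$ found around neighbouring points are then connected in $\cV^v\cap D$. A connected subset of $\cV^u$ of diameter at least $R$ that contains $y$ is likewise connected to the component found around $y$.
\end{proof}

\begin{lemma}\label{lem:compact}
For each $n$ let $(O^n_i)_i$ be countably many disjoint measurable subsets of $\R^d$. Assume that $|\R^d\setminus\bigcup_iO_i^n|\to0$ and $\limsup_n\sum_i\Per(O_i^n)\le2a<\infty$. Then a subsequence of $\sum_i1_{O_i^n\times O_i^n}$ converges in $\cX$ to some $\Pi$ with $\cA(\Pi)\le a$.
\end{lemma}

\begin{proof}
A set of finite perimeter has finite volume or a complement of finite volume. At most one of the $O_i^n$ is of the second kind, and we give it the index $0$. We order the others by decreasing standard Gaussian measure $\gamma$. Then $\gamma(O_i^n)\le1/i$, and the isoperimetric inequality gives
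\begin{equation}\label{1.tail}
\sum_{i>m}\gamma(O_i^n)\le m^{-1/d}\sum_{i>m}|O_i^n|^{1-1/d}\le Cm^{-1/d}.
\end{equation}
By compactness in $BV$ and diagonal extraction, each $O_i^n$ converges locally in measure to a set $E_i$. The $E_i$ are disjoint, and $\sum_i\Per(E_i)\le2a$ by lower semi-continuity. By (\ref{1.tail}) they cover $\R^d$ up to a null set, and the convergence in $\cX$ holds.
\end{proof}

\section{Blocks and the components of the vacant set}

We now attach a component of $\cV_t$ to most blocks that the walk does not visit too often. We fix $u_*/2<\beta<\alpha<u_*$, and consider $w,t$ such that
\begin{equation}\label{2.scales}
\text{$w$ is large and $t\ge w^{5/2}$; \quad $L$ is the largest power of two below $w^{1/(12d)}$.}
\end{equation}

An {\it $\ell$-block} is a box $B$ as in (\ref{1.boxes}) with $x\in\ell\Z^d$. Set $n_\alpha=\lceil\alpha\cp(D)\rceil$ and $n_\beta=\lceil\beta\cp(D)\rceil$. Let $W_B\subseteq W_B'$ be the sets of points of $D$ not visited by the first $n_\alpha$, respectively $n_\beta$, excursions of $X^0,X^1,\dots$ The block is {\it good} if $0\notin U$ and
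\begin{align}
&\text{$W_B\cap B$ contains a connected set $\cC_B$ of diameter at least $\ell/12$,}\label{2.G1}\\
&\text{any two connected subsets of $W_B\cap B(x,4\ell)$ of diameter at least $\ell/24$}\label{2.G2}\\
&\text{are connected in $W'_B$,}\nonumber\\
&\text{the first $n_\beta$ excursions spend at least $c_0\ell^d$ steps in $B(x,6\ell)$.}\label{2.G3}
\end{align}
Otherwise it is {\it bad}. The constant $c_0$ is chosen below. The block is {\it visited} if $X$ enters $D$ by time $t$. It is {\it high} if $X$ completes at least $n_\beta$ excursions by time $t$. It is {\it open} if it is not visited, or if it is good and not high.

We first count families of visited blocks. Order $k$ such blocks by the entrance times of their boxes $D$. The $\ell^1$-norms of the increments between successive entrance points add up to at most $t$, and each point lies in at most $C$ boxes $D$. Hence
\begin{equation}\label{2.count}
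\begin{array}{l}
\text{every family of $k$ visited $\ell$-blocks belongs to a deterministic list}\\
\text{of at most $C^k\binom{t+dk}{dk}\le(C(1+t/k))^{dk}$ families.}
\end{array}
\end{equation}

\begin{proposition}\label{prop:bad}
There are constants $c_0$ and $\ell_0$ such that, with probability at least $1-\exp(-ctw^{-19/12})$,
\begin{equation}\label{2.few}
\text{for each dyadic $\ell\in[\ell_0,L]$, at most $t\ell^{-18d}$ visited $\ell$-blocks are bad.}
\end{equation}
\end{proposition}

\begin{proof}
Choose $\beta<\beta^+<\alpha^-<\alpha<\alpha^+<u_*$. A block with $0\notin U$ is good if the following hold:
\begin{itemize}
\item (\ref{1.sandwich}) for the triples $(\beta/2,\beta,\beta^+)$ and $(\alpha^-,\alpha,\alpha^+)$;
\item Lemma \ref{lem:local} i) at level $\alpha^+$, and ii) at levels $(u,v)=(\alpha^-,\beta^+)$;
\item at least $c_0\ell^{d-2}$ excursions of $\cJ^{\beta/2}$ stay in $B(x,6\ell)$ during their first $\ell^2$ steps.
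\end{itemize}
The last number is a Poisson variable of mean at least $c\ell^{d-2}$, and we take $c_0=c/2$. By Lemma \ref{lem:slt}, for large $\ell$, $k$ given blocks with $0\notin U$ and base points $3\ell^2$ apart are all bad with probability at most $e^{-k\ell^c}$.

At most $C\ell^d$ blocks have $0\in U$, and this is less than half of $t\ell^{-18d}\ge w$. So if (\ref{2.few}) fails at scale $\ell$, there are $k=\lceil ct\ell^{-19d}\rceil$ bad visited blocks as above. By (\ref{2.count}) this has probability at most $(C\ell^{19d^2}e^{-\ell^c})^k\le e^{-k}$, if $\ell_0$ is a large power of two. We conclude by summing over $\ell$, since $k\ge ctw^{-19/12}$.
\end{proof}

To an open block $B$ we attach a component $\sK(B)$ of $\cV_t$. If $B$ is not visited, it is the component containing $D$. Otherwise $B$ is not high, so that $W'_B\subseteq\cV_t$, and we take the component containing $\cC_B$. In both cases $\sK(B)$ meets $B$.

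\begin{lemma}\label{lem:glue}
Let $B,B'$ be open. Suppose that they have the same size and are at distance one, or that one is a dyadic child of the other. Then $\sK(B)=\sK(B')$.
\end{lemma}

\begin{proof}
Let $B$ have base point $x$ and side $\ell$. Then $B'\subseteq B(x,2\ell)$ and $B'$ has side at least $\ell/2$. The same holds with the roles exchanged. If $B$ is not visited, then $B'\subseteq D\subseteq\sK(B)$ and the claim follows. So assume that both blocks are visited, and that the $n_\alpha$-th excursion for $B$ ends no later than the corresponding one for $B'$. At that moment $\cC_{B'}$ is still unvisited, so $\cC_{B'}\subseteq W_B$. By (\ref{2.G2}) it is connected to $\cC_B$ in $W'_B\subseteq\cV_t$.
\end{proof}

\begin{lemma}\label{lem:except}
On the event (\ref{2.few}) there is a set $\cN\subseteq\Z^d$ with $|\cN|\le Ct$, such that $B\setminus\cN\subseteq\sK(B)$ for every open $L$-block $B$.
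\end{lemma}

\begin{proof}
Let $\cN$ be the union of the visited $\ell_0$-blocks and of the blocks with side in $[\ell_0,L]$ that are not open. The inclusion follows from Lemma \ref{lem:glue}, applied to the nested blocks containing a given point. The visited $\ell_0$-blocks cover at most $Ct$ sites, and by (\ref{2.few}) so do the bad visited blocks. The remaining blocks are good and high. By (\ref{2.G3}), for each of them the walk spends at least $c|B(x,6\ell)|$ of its first $t$ steps in $B(x,6\ell)$. By Vitali's covering lemma, the union of these balls has at most $Ct$ sites.
\end{proof}

\section{An energy estimate for the interfaces}

The next theorem is the source of all our upper bounds. One should think of $u_*F^2$ as a lower bound for the occupation-time profile of the walk.

\begin{theorem}\label{thm:energy} (Energy estimate, $0<\eta<1$)

For large $w$ and $t\ge w^{5/2}$, the following holds with $P_0$-probability at least $1-\exp(-(1-\eta)t/w^2)$. There are a Lipschitz function $F:\R^d\to[0,1]$ tending to $0$ at infinity, a finite union $Z$ of closed cubes, and a set $\cN\subseteq\Z^d$, such that
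\begin{align}
&u_*\int F^2\le(1+\eta)\,t,\qquad \frac{u_*}{2d}\int|\nabla F|^2\le(1+\eta)\,\frac t{w^2},\label{3.i}\\
&|Z|+\area(\partial Z)\le tw^{-5/4},\qquad|\cN|\le Ct .\label{3.ii}
\end{align}
Moreover, to each component $\Omega$ of the open set $\{F<1\}\setminus Z$ there corresponds a component $\sK(\Omega)$ of $\cV_t$ such that, for all $z\in\Omega$,
\begin{equation}\label{3.iii}
\text{$z$ is within distance $\sqrt w$ of $\sK(\Omega)$, \ and \ $[z]\in\sK(\Omega)\cup\cN$.}
\end{equation}
\end{theorem}

We choose $\ve>0$ and $\beta<\alpha<u_*$ with $u_*(1+\ve)\le(1+\eta)\beta(1-2\ve)^2$, and set
\[
S=t/w^2,\qquad\lambda_0=\ve/w^2,\qquad\lambda_1=1/(\ve w^2).
\]
In this section all blocks are $L$-blocks. A family of blocks is {\it sparse} if the base points are at mutual distance at least $L^3$. We identify the family with the union $A$ of its boxes $D$.

Let $\lambda\le\lambda_1$, and suppose that a finite set $A$ does not meet $B(x,L^3/2)$. In $B(x,L^3/4)$ the function $f_A^\lambda$ differs from the harmonic function with the same boundary values by at most $C\lambda L^6\le1/L$. The gradient estimate for harmonic functions shows that
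\begin{equation}\label{3.osc}
\text{the oscillation of $f^\lambda_A$ on $B(x,L^2+1)$ is at most $C/L$.}
\end{equation}

\begin{lemma}\label{lem:exp}
For a sparse family $A$ of $k\ge1$ blocks and $0<\lambda\le\lambda_1$,
\[
P_0[\text{all blocks of the family are high}]\le\exp\big\{\lambda t-\beta\cp_\lambda(A)+Ck\cp(D)/L\big\}.
\]
\end{lemma}

\begin{proof}
Write $f=f^\lambda_A$. Let $\sigma_1<\tau_1<\sigma_2<\cdots$ be the successive entrance times in $A$ and exit times from the corresponding box $U$. By the strong Markov property at $\tau_j$,
\[
M_j=(1+\lambda)^{-\sigma_j}\,1\{\sigma_j<\infty\}\prod_{i<j}f(X_{\tau_i})^{-1}
\]
is a non-negative supermartingale, and $M_1\le1$. Let $m_D$ be the maximum of $f$ on the outer boundary of $U$. Suppose that all blocks are high, and let $j$ be the number of excursions completed by time $t$. Since $-\log f\ge1-f$, we have $\log M_j\ge-\lambda t+(n_\beta-1)\sum_D(1-m_D)$. By the maximal inequality, the probability in question is at most
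\begin{equation}\label{3.mart}
\exp\Big\{\lambda t-(n_\beta-1)\sum_D(1-m_D)\Big\}.
\end{equation}

Fix $D$ and let $A'=A\setminus D$. If the last visit of the killed walk to $A$ is in $D$, then either the walk never hits $A'$, or it returns from $A'$ to $D$. We also have $f\le f^\lambda_{A'}+f_D^\lambda$. With (\ref{1.return}) and (\ref{3.osc}) it follows that on $D$
\[
G_\lambda(e_A^\lambda1_D)\le1-f^\lambda_{A'}+C/L\le1-m_D+C'/L .
\]
We integrate against $e_D^\lambda$. By symmetry of $G_\lambda$, the left side gives $e_A^\lambda(D)$. Summing over $D$, we obtain
\begin{equation}\label{3.charge}
\cp_\lambda(A)\le\cp_\lambda(D)\sum_D(1-m_D+C/L).
\end{equation}
Let $h=P_\cdot[H_D<\infty]$ and $\delta=\max_{U^c}h\le C/L$. The test function $(h-\delta)_+/(1-\delta)$ gives $\cp_\lambda(D)\le(1-\delta)^{-2}\cp(D)+\lambda|U|\le(1+C/L)\cp(D)$. Hence $n_\beta-1\ge\beta\cp_\lambda(D)-C\cp(D)/L$. The lemma now follows from (\ref{3.mart}) and (\ref{3.charge}).
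\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
For a sparse family $A$ set
\[
\Phi(A)=\max_{\lambda_0\le\lambda\le\lambda_1}\{\beta\cp_\lambda(A)-\lambda t\}.
\]
We build $A$ greedily, starting from the empty family. As long as $\Phi(A)<S$, we look for a high block whose addition keeps the family sparse and which satisfies $\min_Df_A^{\lambda_1}<1-2\ve$. If there is one, we add it. Otherwise we stop.

For such a block, (\ref{3.osc}) gives $f_A^{\lambda_1}\le1-\ve$ on $D$. Since $\langle f^{\lambda_1}_{A\cup D},e_A^{\lambda_1}\rangle=\cp_{\lambda_1}(A)$, we get
\[
\cp_{\lambda_1}(A\cup D)-\cp_{\lambda_1}(A)=\cE_{\lambda_1}(f^{\lambda_1}_{A\cup D}-f^{\lambda_1}_A)\ge\ve^2\cp(D).
\]
On the other hand, $\Phi(A)<S$ implies $\cp_{\lambda_1}(A)\le CS$, and $S\ge\sqrt w\ge\cp(D)$. So the procedure selects at most $k_0=\lceil CS/\cp(D)\rceil$ blocks, and $k_0\cp(D)\le C'S$. By (\ref{2.count}) it has at most $\exp(CS\log w/L)$ possible outcomes. By Lemma \ref{lem:exp}, it ends with $\Phi(A)\ge S$ with probability at most $\exp(-S+CS\log w/L)$. Together with Proposition \ref{prop:bad}, this shows that with the required probability (\ref{2.few}) holds and the final family has $\Phi(A)<S$. We work on this event.

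Let $Z$ be the union of the cubes $x+[0,L]^d$ for the bad visited blocks, and of the cubes $x+[-2L^3,2L^3]^d$ for the selected blocks. Then $|Z|+\area(\partial Z)\le CtL^{-17d}+Ck_0L^{3d}\le tw^{-5/4}$. With $\cN$ from Lemma \ref{lem:except} we have (\ref{3.ii}). No further block could be added, and $f_A^\lambda$ decreases in $\lambda$. Hence
\begin{equation}\label{3.cover}
\text{$f_A^\lambda\ge1-2\ve$ on $D$, for all $\lambda\le\lambda_1$ and all high blocks with $x+[0,L]^d\not\subseteq Z$.}
\end{equation}

We now choose $\lambda$. The mass $m(\lambda)=\beta\|f_A^\lambda\|_2^2$ is continuous in $\lambda$, and $\Phi(A)<S$ says that $\beta\cE(f^\lambda_A)+\lambda(m(\lambda)-t)<S$ on $[\lambda_0,\lambda_1]$. If $m(\lambda_0)\le t$ we take $\lambda=\lambda_0$. If $m(\lambda_1)\ge t$ we take $\lambda=\lambda_1$. Otherwise we take $\lambda$ with $m(\lambda)=t$. In each case $f=f^\lambda_A$ satisfies
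\[
\beta\|f\|_2^2\le(1+\ve)t,\qquad\beta\cE(f)\le(1+\ve)S .
\]
Let $\wt f$ be the multilinear interpolation of $f$. By Jensen's inequality $\int\wt f^2\le\|f\|_2^2$ and $\frac1{2d}\int|\nabla\wt f|^2\le\cE(f)$. Thus $F=\min\{1,\wt f/(1-2\ve)\}$ satisfies (\ref{3.i}).

Finally, let $\Omega$ be a component of $\{F<1\}\setminus Z$. By (\ref{3.cover}), the blocks containing the points $[z]$, $z\in\Omega$, are all open. Any two of them are linked by a chain of such blocks, with successive ones at distance one. By Lemma \ref{lem:glue} they have the same component $\sK(B)$, which we call $\sK(\Omega)$. It meets each of these blocks, and Lemma \ref{lem:except} gives the rest of (\ref{3.iii}).
\end{proof}

\begin{corollary}\label{cor:area} (Area estimate, $0<a<a'$)

Under (\ref{0.3}) there are numbers $\delta_N\to0$ and events $\cG_N=\cG_N(a,a')$ with
\begin{equation}\label{3.GN}
\limsup_N\frac1{s_N}\log P_0[\cG_N^c]\le-\kappa a^2 .
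\end{equation}
On $\cG_N$ there are disjoint open sets $O_i\subseteq\R^d$, distinct components $\sK_i$ of $\cV_t$, with $\sK_0$ the infinite one, and a set $Y\supseteq\R^d\setminus\bigcup_iO_i$, such that
\begin{equation}\label{3.cells}
\sum_i\Per(O_i)\le2a',\qquad|Y|\le\delta_N,\qquad[Nz]\in\sK_i\ \text{ for all }z\in O_i\setminus Y .
\end{equation}
\end{corollary}

\begin{proof}
Let $b=(a+a')/2$ and $w=t/(\sqrt\kappa\,bN^{d-1})$, so that $t/w^2=\kappa b^2s_N$. By (\ref{0.3}) we have $1\ll w\ll N$, and so $t\ge w^{5/2}$ for large $N$. Let $\cG_N$ be the event of Theorem \ref{thm:energy} with $\eta$ small. Then (\ref{3.GN}) holds. By (\ref{3.i}), and since $\sqrt{2d\kappa}=u_*$,
\[
\int|\nabla(F^2)|\le2\|F\|_2\|\nabla F\|_2\le2(1+\eta)\,bN^{d-1}.
\]
The coarea formula provides $s\in(\eta,1)$ with $\area\{F^2=s\}\le2\frac{1+\eta}{1-\eta}bN^{d-1}$.

List the distinct components $\sK(\Omega)$ as $\sK_0,\sK_1,\dots$, where $\sK_0$ comes from the unbounded $\Omega$. It is infinite by (\ref{3.iii}). Let $\Omega_i$ be the union of the $\Omega$ with $\sK(\Omega)=\sK_i$, and define $O_i$ by $NO_i=\Omega_i\cap\{F^2<s\}$. The boundary of $NO_i$ is contained in $(\Omega_i\cap\{F^2=s\})\cup\partial Z$. A set has density $1/2$ on its reduced boundary, so a point of $\partial Z$ lies in at most two of the reduced boundaries. Hence
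\[
\sum_i\Per(NO_i)\le\area\{F^2=s\}+2\area(\partial Z)\le2a'N^{d-1}
\]
for small $\eta$ and large $N$. Define $Y$ by $NY=\{F^2\ge s\}\cup Z\cup\{z:[z]\in\cN\}$. By (\ref{3.i}) and (\ref{3.ii}), $|Y|\le Ct/N^d\to0$.
\end{proof}

\section{Closing a surface}

We now prove the lower bounds, starting with a single patch. We call a subset of $\R^d$ {\it $r$-sealed} at time $n$ if every component of $\cV_n$ with a point within distance one of it has diameter at most $r$. This property persists at all later times.

\begin{proposition}\label{prop:patch}
Let $Q\subseteq\R^d$ be compact and non-empty. Let $g\ge0$ be Lipschitz with compact support and $g^2>u_*$ on $Q$. Let $\tau>\int g^2$ and $b>\frac1{2d}\int|\nabla g|^2$. For $y\in\R^d$, let $\rho$ be the first time at which $y+wQ$ is $\sqrt w$-sealed and the walk is at $[y]$. Then for large $w$, uniformly in $y$,
\begin{equation}\label{4.patch}
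P_{[y]}[\rho\le\tau w^d]\ge\exp(-bw^{d-2}).
\end{equation}
\end{proposition}

\begin{proof}
We convolve $g$ with the probability density proportional to $\exp(-\sqrt{1+|z/\delta|_2^2})$. For small $\delta$ the result $\phi$ satisfies $\phi^2>u''>u'>u_*$ near $Q$, for some $u',u''$. It is positive, decays exponentially, and satisfies $|\nabla\phi|+|\nabla^2\phi|\le C\phi$. Its mass and energy do not exceed those of $g$.

Set $\varphi(x)=\phi((x-y)/w)$ on $\Z^d$. Let $\wt P$ govern the chain that jumps from $x$ to a neighbour $x'$ with probability $\varphi(x')/(2d\,\op\varphi(x))$. It is reversible for $\pi=\varphi\,\op\varphi/\Gamma$, where
\begin{equation}\label{4.Gamma}
\Gamma=\langle\varphi,\op\varphi\rangle\sim w^d\int\phi^2,\qquad\text{and also}\qquad\cE(\varphi)\sim\frac{w^{d-2}}{2d}\int|\nabla\phi|^2 .
\end{equation}
On paths of $n$ steps, the density of $\wt P_x$ with respect to $P_x$ is
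\begin{equation}\label{4.dens}
\prod_{i<n}\frac{\varphi(X_{i+1})}{\op\varphi(X_i)}=\frac{\varphi(X_n)}{\varphi(X_0)}\exp\sum_{i<n}v(X_i),\qquad v=\log\frac{\varphi}{\op\varphi}.
\end{equation}
Each factor on the left is at least $1-C/w$, and $|v|\le C/w^2$. We set
\[
T=\lceil w^2\log^5w\rceil,\qquad m=\Gamma/T,\qquad k=\lceil m+m^{2/3}\rceil .
\]

\medskip\noindent{\it Step 1.} We show that $k$ independent paths of $T$ steps with law $\wt P_\pi$ together $\sqrt w$-seal $y+wQ$, with probability tending to one. Since $m\to\infty$, it suffices to prove this for a Poisson number of paths with mean $m$. Take $L$ from (\ref{2.scales}), and boxes $D,U$ at scale $L$ with base point within distance one of $y+wQ$. Let $r=[\sqrt w]$ and $n=\lceil w^2\rceil$.

By (\ref{4.dens}), $\wt P_x[X_s=x']\le Cs^{-d/2}$ for $x,x'\in D$ and $1\le s\le2n$. By reversibility and the Cauchy--Schwarz inequality, the bound $Cw^{-d}$ for $s=2n$ extends to all larger $s$. So for $x$ on the inner boundary of $D$,
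\[
\wt P_x[\wt H_D>T]\ge(1-C/w)^re_D(x)-CL^d(r^{-1/2}+Tw^{-d})\ge(1-o(1))\,e_D(x),
\]
where we used $e_D(x)\ge c/L$. By time reversal, the mean number of paths that first enter $D$ at $x$, no later than time $T-r$, is
\[
m\sum_{s=0}^{T-r}\pi(x)\wt P_x[\wt H_D>s]\ge(1-o(1))\,u''e_D(x).
\]
We keep the first excursion of each such path. By (\ref{4.dens}), these excursions form a Poisson process that dominates the part of $\cJ^{u'}$ made of excursions with at most $r$ steps. The probability that $\cJ^{u'}$ contains a longer one is at most $CL^de^{-cr/L^4}$. Lemma \ref{lem:local} iii) and a union bound over at most $Cw^d$ base points complete this step.

\medskip\noindent{\it Step 2.} Let $\cG$ be the set of $k$-tuples of paths of $T$ steps that $\sqrt w$-seal $y+wQ$ and have all their endpoints within distance $w\log^2w$ of $y$. Let $\wt{\bf P}$ be the law of the $k$ independent paths. Then $\wt{\bf P}[\cG]\to1$.

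We let the simple random walk trace the paths of a tuple in $\cG$ one after the other, and then return to $[y]$. Each of the $k+1$ trips before, between and after the paths takes $n$ or $n+1$ steps, according to parity. By the Gaussian lower bound each trip has probability at least $e^{-C\log^4w}$. The total time is $(1+o(1))\Gamma\le\tau w^d$. For each of the $2^{k+1}$ choices of durations, different tuples give disjoint events. Since $k\log^4w=o(w^{d-2})$, we obtain
\[
P_{[y]}[\rho\le\tau w^d]\ge e^{-o(w^{d-2})}\,|\cG|\,(2d)^{-kT}\ge e^{-o(w^{d-2})}\,\wt{\bf E}[1_\cG\,e^{-\Lambda}].
\]
Here $\Lambda$ is the sum of $v$ over the first $T$ positions of the $k$ paths. The last inequality uses (\ref{4.dens}), $\pi\le1$, and the bound $e^{C\log^2w}$ for the ratio of the values of $\varphi$ at the ends of a path.

We have $|\Lambda|\le Cw^{d-2}$. By stationarity and $\log s\le s-1$,
\[
\wt{\bf E}[\Lambda]=kT\langle\pi,v\rangle\le kT\,\cE(\varphi)/\Gamma=(1+o(1))\,\cE(\varphi).
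\]
Jensen's inequality under $\wt{\bf P}[\,\cdot\,|\cG]$, together with (\ref{4.Gamma}), now gives (\ref{4.patch}).
\end{proof}

By a {\it polyhedral surface} we mean a finite union of closed $(d-1)$-dimensional simplices.

\begin{theorem}\label{thm:seal} (Sealing lower bound)

Let $\Sigma$ be a non-empty polyhedral surface, and $\cS_N$ the event that $N\Sigma$ is $\sqrt N$-sealed at time $t$. Under (\ref{0.3}),
\begin{equation}\label{4.seal}
\liminf_N\frac1{s_N}\log P_0[\cS_N]\ge-\kappa\area(\Sigma)^2 .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that the simplices overlap in zero area. Let $h=\area(\Sigma)$ and $\eta>0$. Let $Q$ be a $(d-1)$-dimensional cube of side $M$, centred at $0$ and parallel to one of the simplices, and let $d_Q$ be the Euclidean distance to $Q$. For $g=\sqrt u\,(e^{-d_Q}-\delta)_+$, both $\int g^2$ and $\int|\nabla g|^2$ are at most $u\int e^{-2d_Q}=uM^{d-1}+O(M^{d-2})$. Choose $u_*<u<(1+\eta)u_*$, then $\delta$ small and $M$ large. Proposition \ref{prop:patch} applies with $\tau=(1+\eta)u_*M^{d-1}$ and $b=\tau/(2d)$.

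Set $w=t/((1+2\eta)u_*hN^{d-1})$, so that $1\ll w\ll N$. Tiling the hyperplane of each simplex, we cover $N\Sigma$ by $n\sim h(N/(Mw))^{d-1}$ patches $y+wQ$. The patches that meet a given simplex form a connected set. So the centres can be visited from the origin in at most $C(n+N/w)\le C'n$ hops of length at most $w$. The walk makes such a hop within $2w^2$ steps with probability at least $cw^{-d}$.

We let the walk seal the patches in turn. This takes time at most $n(\tau w^d+Cw^2)\le t$. By the strong Markov property,
\[
-\log P_0[\cS_N]\le n\Big(\frac{\tau w^{d-2}}{2d}+C\log w\Big)\le\frac t{2dw^2}=(1+2\eta)^2\kappa h^2s_N .
\]
Letting $\eta\to0$ gives (\ref{4.seal}).
\end{proof}

\section{Large deviations for the partition into vacant components}

In this section we combine Corollary \ref{cor:area} and Theorem \ref{thm:seal}. We need two geometric lemmas. For a polyhedral surface $\Sigma$, possibly empty, let $\Pi_\Sigma\in\cX$ describe the partition into the components of $\R^d\setminus\Sigma$. We call $\Sigma$ {\it reduced} if $\area(\Sigma)=\cA(\Pi_\Sigma)$.

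\begin{lemma}\label{lem:approx}
If $\cA(\Pi)<\infty$, there are reduced polyhedral surfaces $\Sigma_n$ with $\Pi_{\Sigma_n}\to\Pi$ and $\limsup_n\area(\Sigma_n)\le\cA(\Pi)$.
\end{lemma}

\begin{proof}
Merging the cells of large index does not increase $\cA$, so we may assume that there are finitely many cells. By \cite{BCG}, a finite partition of $\R^d$ with finite interface area is an $L^1_{\rm loc}$-limit of finite partitions with polyhedral interfaces, with convergence of the areas. So we may assume that the cell label is locally constant off a polyhedral surface $\Sigma$ of area $\cA(\Pi)$.

A cell may still consist of several of the finitely many components of $\R^d\setminus\Sigma$. We link the components of each cell by segments with endpoints off $\Sigma$. As $d\ge3$, the segments can be chosen pairwise disjoint. We thicken each segment to an open rectangular tube of width $r$, and give the tube the label of its endpoints. Let $\Sigma^r$ be obtained from $\Sigma$ by deleting the tubes and adding their lateral boundaries. Its area is at most $\cA(\Pi)+Cr^{d-2}$. For small $r$ the new label is locally constant off $\Sigma^r$. Removing the segments does not disconnect any component of $\R^d\setminus\Sigma$. Hence two given points of a cell, off $\Sigma$ and the segments, are connected in $\R^d\setminus\Sigma^r$ when $r$ is small. It follows that $\Pi_{\Sigma^r}\to\Pi$ almost everywhere.

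Finally, we write $\Sigma^r$ as a union of faces of a hyperplane arrangement, and discard the faces that have the same component on both sides. This does not change $\Pi_{\Sigma^r}$, because a skeleton of codimension two does not disconnect a connected open set. The remaining surface is reduced.
\end{proof}

\begin{lemma}\label{lem:rigid}
If $\Pi\le\Pi_\Sigma$ and $\cA(\Pi)\le\cA(\Pi_\Sigma)$, then $\Pi=\Pi_\Sigma$.
\end{lemma}

\begin{proof}
Each component $G_j$ of $\R^d\setminus\Sigma$ is a union of cells $E_i$ of $\Pi$. By subadditivity, $\sum_i\Per(E_i;\Sigma)\ge\sum_j\Per(G_j;\Sigma)=2\cA(\Pi_\Sigma)$. So no $E_i$ has any perimeter off $\Sigma$, and $1_{E_i}$ is almost everywhere constant on each $G_j$.
\end{proof}

\begin{theorem}\label{thm:ldp} (The large deviation principle)

The function $\kappa\cA^2$ has compact level sets in $\cX$. Under (\ref{0.3}), for closed $\cC\subseteq\cX$ and open $\cU\subseteq\cX$,
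\begin{align}
&\limsup_N\frac1{s_N}\log P_0[\Pi_N\in\cC]\le-\inf_{\cC}\kappa\cA^2,\label{5.up}\\
&\liminf_N\frac1{s_N}\log P_0[\Pi_N\in\cU]\ge-\inf_{\cU}\kappa\cA^2.\label{5.low}
\end{align}
\end{theorem}

\begin{proof}
Compactness of the level sets follows from Lemma \ref{lem:compact}. On $\cG_N(a,a')$, the functions $\Pi_N$ and $\sum_i1_{O_i\times O_i}$ agree on $Y^c\times Y^c$. So by the same lemma, any sequence of values of $\Pi_N$ taken on these events, with $N\to\infty$, has a limit point with $\cA\le a'$. If $a<a'<\inf_\cC\cA$, it follows that $\{\Pi_N\in\cC\}\subseteq\cG_N^c$ for large $N$. This proves (\ref{5.up}).

By Lemma \ref{lem:approx}, it remains to show that the left side of (\ref{5.low}) is at least $-\kappa h^2$, when $\Sigma$ is reduced, has area $h$, and $\Pi_\Sigma\in\cU$. If $h=0$, then $\Pi_\Sigma$ is the only zero of $\cA$, and (\ref{5.up}) gives $P_0[\Pi_N\in\cU]\to1$. So let $h>0$.

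Let $z,z'$ lie in different components of $\R^d\setminus\Sigma$. For large $N$, any lattice path from $[Nz]$ to $[Nz']$ passes within distance one of $N\Sigma$ and has diameter larger than $\sqrt N$. Hence $\Pi_N(z,z')=0$ on $\cS_N$. We claim that for some $a'>a>h$ and all large $N$,
\begin{equation}\label{5.incl}
\cS_N\cap\cG_N(a,a')\subseteq\{\Pi_N\in\cU\}.
\end{equation}
Otherwise we could choose counterexamples with $a'\downarrow h$, $N\to\infty$ and $\delta_N\to0$. By Lemma \ref{lem:compact} they would have a limit point $\Pi\notin\cU$ with $\cA(\Pi)\le h$. By the preceding observation $\Pi\le\Pi_\Sigma$, which contradicts Lemma \ref{lem:rigid}.

By (\ref{3.GN}) and (\ref{4.seal}), $P_0[\cG_N^c]=o(P_0[\cS_N])$. So (\ref{5.incl}) and (\ref{4.seal}) give the required bound.
\end{proof}

\section{Applications}

We call {\it body} a compact convex set with non-empty interior, or the closure of a non-empty bounded open set with smooth boundary. We use two properties of a body $K$. First, $|\partial K|=0$. Second,
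\begin{equation}\label{6.push}
\begin{array}{l}
\text{there are diffeomorphisms $\Psi_n$ of $\R^d$ with $K\subseteq\Psi_n({\rm int}\,K)$,}\\
\text{whose derivatives tend uniformly to the identity.}
\end{array}
\end{equation}
One can take dilations in the convex case, and the flow of an outward vector field in the smooth case.

Let $\cH^N=\{z\in\R^d:[Nz]\in\cH_t\}$. By (\ref{3.cells}), on $\cG_N$
\begin{equation}\label{6.hull}
\text{the sets $\cH^N$, $O_0^c$ and $\textstyle\bigcup_{i\ne0}O_i$ coincide outside $Y$.}
\end{equation}

\begin{theorem}\label{thm:body} (Fast disconnection, $K$ a body)

Under (\ref{0.3}), $\ \lim_N s_N^{-1}\log P_0[K_N\subseteq\cH_t]=-\kappa\,a(K)^2$.
\end{theorem}

\begin{proof}
Let $0<a<a'<a(K)$. On $\cG_N(a,a')$, one of the last two sets in (\ref{6.hull}) has perimeter at most $a'$. Call it $E_N$. Its volume is finite, hence bounded by the isoperimetric inequality. Suppose that $\cG_N$ and $\{K_N\subseteq\cH_t\}$ are compatible for infinitely many $N$. Then $|K\setminus E_N|\to0$ along such configurations. A limit point of $E_N$ has finite volume, contains $K$ up to a null set, and has perimeter at most $a'$. This is impossible, so the upper bound follows from (\ref{3.GN}).

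For the lower bound let $\ve>0$. Take $E\supseteq K$ of finite volume with $\Per(E)<a(K)+\ve$. For large $n$, $\Psi_n(E)$ satisfies the same bound and contains a neighbourhood of $K$. We cut off and mollify its indicator function, and interpolate on a fine triangulation. This gives a piecewise affine function $h$ with compact support, $h=1$ on $K$, and $\int|\nabla h|<a(K)+\ve$. By the coarea formula, for some $s\in(0,1)$, $\Sigma=\{h=s\}$ is a polyhedral surface of area less than $a(K)+\ve$. Every path from $NK$ to infinity meets $N\Sigma$, so $K_N\subseteq\cH_t$ on $\cS_N$. We conclude by Theorem \ref{thm:seal}.
\end{proof}

\begin{theorem}\label{thm:hull} (Enclosed volume and shape)

Suppose that $V/t\to\infty$ and $V/t^{d/(d-1)}\to0$. Then (\ref{0.8}) holds. Moreover, for each $\ve>0$, the following has probability tending to one given $|\cH_t|\ge V$. There is a Euclidean ball of volume $V$ whose set of lattice points differs by at most $\ve V$ sites both from $\cH_t$ and from the largest finite component of $\cV_t$.
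\end{theorem}

\begin{proof}
With $N=V^{1/d}$ the assumptions become (\ref{0.3}), and the event is $\{|\cH^N|\ge1\}$. The lower bound in (\ref{0.8}) follows from Theorem \ref{thm:body}, applied to balls of volume slightly larger than one.

On $\cG_N(a,a')$ let $v=\sum_{i\ne0}|O_i|$, and let $O_1$ have the largest volume $v_1$ among these sets. If $|\cH^N|\ge1$, then $v\ge1-\delta_N$. By the isoperimetric inequality,
\begin{equation}\label{6.iso}
2a'\ge\Per(O_0)+\sum_{i\ne0}\Per(O_i)\ge\omega v^{1-1/d}+\omega\,v\,v_1^{-1/d}\ge2\omega v^{1-1/d}.
\end{equation}
For $a'<\omega$ and large $N$ this is impossible, which gives the upper bound.

Now take $\omega<a<a'$. By (\ref{0.8}) and (\ref{3.GN}), $\cG_N$ has conditional probability tending to one. If $a'$ is close to $\omega$, then (\ref{6.iso}) forces $v$ and $v_1$ to be close to $1$, and $\Per(O_1)$ to be close to $\omega$. By \cite{FMP}, a set whose isoperimetric ratio is close to that of a ball is close in measure to a ball of the same volume. By (\ref{3.cells}) and (\ref{6.hull}), this passes from $O_1$ to the rescaled component $\sK_1$ and to $\cH^N$. In particular $\sK_1$ is the largest finite component.
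\end{proof}

We end with times of order $N^d$. For a body $K$ and $\tau>0$ we define
\begin{equation}\label{6.J}
J(\tau)=\inf\Big\{\frac{u_*}{2d}\int|\nabla\psi|^2:\ u_*\int(1-|\psi|)^2\le\tau\Big\}.
\end{equation}
The infimum runs over $\psi:\R^d\to[-1,1]$ with $1-\psi\in H^1(\R^d)$ and $\psi\le0$ almost everywhere on $K$. Here $u_*(1-|\psi|)^2$ plays the role of the occupation profile, and the sign of $\psi$ tells on which side of the interface a point lies. We call the two quantities in (\ref{6.J}) the energy and the mass of $\psi$.

\begin{theorem}\label{thm:cross} (Between area and capacity, $K$ a body)

If $N\to\infty$ and $t/N^d\to\tau\in(0,\infty)$, then (\ref{0.9}) holds.
\end{theorem}

\begin{proof}
We start with the lower bound. Let $\psi$ be admissible in (\ref{6.J}). The set $\{0<\psi<1\}$ has positive measure. So multiplying $\psi$ by a constant slightly larger than one, and truncating at $\pm1$, makes the mass strictly smaller than $\tau$ and barely increases the energy. We then compose with $\Psi_n^{-1}$, and cut off and mollify $1-\psi$. We may thus assume that $1-\psi$ is smooth with compact support. Every path from $K$ to infinity meets the compact set $Q=\{\psi=0\}$. The lower bound follows from Proposition \ref{prop:patch} with $w=N$, $y=0$ and $g=\sqrt u\,(1-|\psi|)$, letting $u\downarrow u_*$.

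For the upper bound let $0<j<J(\tau)$, and define $w$ by $t/w^2=jN^{d-2}$. Then $w$ is of order $N$. It suffices to show that, for all small $\eta$ and then large $N$, the event of Theorem \ref{thm:energy} excludes $K_N\subseteq\cH_t$. If not, there are configurations in both events along a sequence with $\eta\to0$ and $N\to\infty$.

For these configurations let $F_N=F(N\cdot)$, and let $N\Omega_N$ be the unbounded component of $\{F<1\}\setminus Z$. We set
\[
\psi_N=1-F_N\ \text{ on }\Omega_N,\qquad\psi_N=-(1-F_N)\ \text{ elsewhere}.
\]
Off $\partial Z/N$ the sign changes only where $F_N=1$. So the distributional gradient of $\psi_N$ is the sum of a function of modulus $|\nabla F_N|$ and a measure of total variation at most $2N^{1-d}\area(\partial Z)\le CN^{-1/4}$. By (\ref{3.i}) and compactness in $BV$, a subsequence converges almost everywhere to a function $\psi$ with $\nabla\psi\in L^2$. By lower semi-continuity and Fatou's lemma, $\psi$ has energy at most $j$ and mass at most $\tau$. By (\ref{3.iii}), each point of $N\Omega_N$ is within distance $\sqrt w$ of the infinite component of $\cV_t$, which avoids $NK$. Hence $\psi\le0$ almost everywhere on $K$.

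It remains to check that $1-\psi\in L^2$. The functions $(1-F_N^2)1_{\Omega_N^c}$ have compact support, and their total variation is at most $2\|F_N\|_2\|\nabla F_N\|_2+o(1)$. By Sobolev's inequality they are bounded in $L^{d/(d-1)}$, and hence in $L^2$, since they take values in $[0,1]$. They dominate the negative part of $\psi_N$. Therefore $1-\psi=(1-|\psi|)+2\psi_-$ is in $L^2$. So $\psi$ is admissible in (\ref{6.J}), which contradicts $j<J(\tau)$.
\end{proof}

\begin{remark}
1) As $\tau\to\infty$ the mass constraint in (\ref{6.J}) disappears. Thus $J(\tau)$ decreases to $\frac{u_*}d\cp_{\R^d}(K)$, in agreement with (\ref{0.1}).

2) We have not treated times $t$ of order $N^{d-1}$. The film then has bounded width, and we expect an anisotropic surface tension.

3) The proofs use interlacements only at fixed levels on either side of $u_*$. They give no rate of convergence, and they say nothing about the vacant set at $u_*$ itself. In particular we do not settle whether it percolates.
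\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara. {\it Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{Bod} T. Bodineau. The Wulff construction in three and more dimensions. {\it Comm. Math. Phys.} 207 (1999).

\bibitem{BCG} A. Braides, S. Conti and A. Garroni. Density of polyhedral partitions. {\it Calc. Var. Partial Differential Equations} 56 (2017).

\bibitem{Cerf} R. Cerf. Large deviations for three dimensional supercritical percolation. {\it Ast\'erisque} 267 (2000).

\bibitem{CP} R. Cerf and \'A. Pisztora. Phase coexistence in Ising, Potts and percolation models. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 37 (2001).

\bibitem{CMN} A. Chiarini, S. Muirhead and M. Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062.

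\bibitem{DS} A. Dembo and A.-S. Sznitman. On the disconnection of a discrete cylinder by a random walk. {\it Probab. Theory Related Fields} 136 (2006).

\bibitem{DGRST} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

\bibitem{FMP} N. Fusco, F. Maggi and A. Pratelli. The sharp quantitative isoperimetric inequality. {\it Ann. of Math.} 168 (2008).

\bibitem{LL} G. F. Lawler and V. Limic. {\it Random walk: a modern introduction}. Cambridge University Press, 2010.

\bibitem{Li} X. Li. A lower bound for disconnection by simple random walk. {\it Ann. Probab.} 45 (2017).

\bibitem{LLW} X. Li, Y. Liu and Y. Wang. Sharp asymptotics of disconnection time of large cylinders by simple and biased random walks. Preprint, 2024.

\bibitem{LS14} X. Li and A.-S. Sznitman. A lower bound for disconnection by random interlacements. {\it Electron. J. Probab.} 19 (2014).

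\bibitem{LS15} X. Li and A.-S. Sznitman. Large deviations for occupation time profiles of random interlacements. {\it Probab. Theory Related Fields} 161 (2015).

\bibitem{MM} L. Modica and S. Mortola. Un esempio di $\Gamma^-$-convergenza. {\it Boll. Un. Mat. Ital. B} 14 (1977).

\bibitem{NS} M. Nitzschner and A.-S. Sznitman. Solidification of porous interfaces and disconnection. {\it J. Eur. Math. Soc.} 22 (2020).

\bibitem{PT} S. Popov and A. Teixeira. Soft local times and decoupling of random interlacements. {\it J. Eur. Math. Soc.} 17 (2015).

\bibitem{S10} A.-S. Sznitman. Vacant set of random interlacements and percolation. {\it Ann. of Math.} 171 (2010).

\bibitem{S17} A.-S. Sznitman. Disconnection, random walks, and random interlacements. {\it Probab. Theory Related Fields} 167 (2017).

\bibitem{S19} A.-S. Sznitman. On macroscopic holes in some supercritical strongly dependent percolation models. {\it Ann. Probab.} 47 (2019).

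\bibitem{Short} A short proof of the lower bound for disconnection by simple random walk. Preprint, arXiv:2612.08989.

\end{thebibliography}

\end{document}
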